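\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=*}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Three-dimensional shrinking K\"ahler-Ricci solitons]{Shrinking K\"ahler-Ricci solitons of superquadratic volume growth exist on exactly thirteen complex threefolds}
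\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complex threefolds that carry a complete shrinking gradient K\"ahler-Ricci soliton whose volume grows faster than quadratically. There are thirteen, and no curvature bound or symmetry is assumed. It follows that there are exactly six asymptotically conical shrinking K\"ahler-Ricci solitons in complex dimension three. It also follows that Type I singularities of the K\"ahler-Ricci flow on threefolds over a base of dimension at least two are modeled on manifolds from this list.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
A \emph{shrinking gradient K\"ahler-Ricci soliton}, or \emph{shrinker}, is a complete K\"ahler manifold $(X,g)$ together with a function $f$ such that
\[
\Ric_g+\nabla^2f=g.
\]
Shrinkers describe how the K\"ahler-Ricci flow $\partial_tg_t=-\Ric_{g_t}$ becomes singular. Suppose that a flow on a compact manifold $M$ has a singularity at time $T$ that is of \emph{Type I}, meaning that $(T-t)|\mathrm{Rm}|$ is bounded. Then for $x\in M$ and $t_i\nearrow T$, a subsequence of $(M,(T-t_i)^{-1}g_{t_i},x)$ converges smoothly to a shrinker \cite{Nab,EMT}. We call these limits the \emph{singularity models} of the flow.

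In complex dimension two, both the models and the singularities are understood. By \cite{CDS,CCD,BCCD,LW}, there are four non-compact shrinkers. They live on
\[
\C^2,\qquad \mathcal F:=\operatorname{Bl}_0\C^2,\qquad \IP^1\times\C,\qquad \mathcal B:=\operatorname{Bl}_p(\IP^1\times\C).
\]
The second was found in \cite{FIK} and the fourth in \cite{BCCD}. Conlon-Hallgren-Ma \cite{CHM} proved that non-collapsed singularities on surfaces are of Type I, so that $\mathcal F$ is their only non-flat model. The Type I bound in the collapsed case is due to Cifarelli-Conlon-Hallgren-Zhang \cite{CCHZ} and Xu-Zhang \cite{XZ}.

In higher dimensions there is a structure theory but, as far as we know, no comparable list. Sun-Zhang \cite{SZ} showed that every shrinker is a Fano fibration over an affine cone. Li-Zhang \cite{LZ} related this fibration to the geometry at infinity, and Esparza-Zhang \cite{EZ} showed that it is K-polystable. Existence is the main difficulty. The explicit asymptotically conical examples, surveyed in \cite[Table 1]{LZ}, all live on vector bundles. Wang-Zhu \cite{WZ26} have recently studied complete shrinkers by way of singular solitons, in a setting where the equation reduces to a real Monge-Amp\`ere equation.

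In this article we settle the existence question for all threefolds whose base has dimension at least two.

\subsection{Main results}
Let $e\subset\mathcal F$ be the exceptional curve. Consider the following threefolds, where a line bundle stands for its total space.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{ll}
\hline
\multicolumn{2}{l}{\emph{Volume growth $r^6$}}\\
$X_1$ & $\C^3$\\
$X_2$, $X_3$ & $\cO_{\IP^2}(-1)$, \ $\cO_{\IP^2}(-2)$\\
$X_4$ & $\cO_{\IP^1\times\IP^1}(-1,-1)$\\
$X_5$ & the blowup of $X_2$ along a line in the zero section\\
$X_6$ & the blowup of $\{x_1x_2+x_3^2+x_4^3=0\}\subset\C^4$ at the origin\\
$X_7$ & $\mathcal F\times\C$\\
$X_8$ & the blowup of $X_7$ along $e\times\{0\}$\\
\hline
\multicolumn{2}{l}{\emph{Volume growth $r^4$}}\\
$X_9$, $X_{10}$ & $\IP^1\times\C^2$, \ $\mathcal B\times\C$\\
$X_{11}$ & $\{x_0^2+a_1x_1^2+a_2x_2^2=0\}\subset\IP^2\times\C^2$\\
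$X_{12}$ & $\IP^1\times\mathcal F$\\
$X_{13}$ & the blowup of $X_{12}$ along $\{\mathrm{pt}\}\times e$\\
\hline
\end{tabular}
\end{center}

\begin{mtheorem}\label{main}
A connected complex threefold carries a complete shrinking gradient K\"ahler-Ricci soliton with $\limsup_{r\to\infty}r^{-2}\operatorname{vol}B(x,r)=\infty$ if and only if it is biholomorphic to one of $X_1,\dots,X_{13}$. These manifolds are pairwise non-biholomorphic, and the volume growth is as indicated.
\end{mtheorem}

The manifolds $X_5,X_6,X_8,X_{11},X_{13}$ are neither products nor among the explicit examples just mentioned. The first three and the last have large symmetry groups, and we claim no priority for any of them that may be covered by \cite{WZ26}. Our proof does not use that paper. The manifold $X_{11}$ is a conic bundle with a double line as a fiber, so it has no counterpart in dimension two.

In the asymptotically conical case we obtain a classification of the metrics themselves.

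\begin{mcor}\label{AC}
Up to biholomorphic isometry, there are exactly six asymptotically conical shrinkers of complex dimension three, one on each of $X_1,\dots,X_6$.
\end{mcor}

For the flow, we obtain a three-dimensional counterpart of the description of Type I models in \cite{CCD}.

\begin{mcor}\label{flow}
Let $(M,(\omega_t)_{t\in[0,T)})$ be a K\"ahler-Ricci flow on a compact K\"ahler threefold with a Type I singularity at time $T$. Suppose that $[\omega_0]-2\pi Tc_1(M)=\Pi^*[\omega']$ for a holomorphic surjection $\Pi$ onto a compact K\"ahler space $(M',\omega')$. If $\dim M'\ge2$, then every singularity model is a shrinker on one of $X_1,\dots,X_{13}$. If $\dim M'=3$, that is, if the flow is non-collapsed, then it is a shrinker on one of $X_1,\dots,X_8$.
\end{mcor}

The growth condition in Theorem \ref{main} is exactly what makes the list finite. The remaining three-dimensional shrinkers are compact or are del Pezzo fibrations over $\C$. They come in continuous families, such as the products of cubic surfaces with $\C$, and we do not classify them. We also do not address uniqueness of the metric on $X_7,\dots,X_{13}$. For that question, see \cite{EZ}.

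\subsection{Outline of Proof}
Section 2 collects the results that we quote and states an existence criterion, Theorem \ref{existence}. It applies in every dimension to manifolds with a torus action of complexity at most one.

In Section 3, we classify the candidate manifolds using Mori theory. Every compact surface in $X$ is the exceptional divisor of an extremal contraction, and this allows an induction on the number of such surfaces. The induction follows Mori-Mukai \cite{MM}, and the two-dimensional fibers that appear also occur in the work of Andreatta-Wi\'sniewski \cite{AW}.

In Section 4, we approximate $X$ by Fano orbifolds $M_N$ of dimension $\dim X+N-1$. A soliton on $M_N$ restricts to a metric on $X$ that solves the shrinker equation with a factor $e^{-h}$ replaced by $(1-h/N)^{N-1}$. Polynomial approximations of the soliton weight also appear in \cite{ALL}, and the framework of weighted solitons is that of \cite{BWN,HL}. The central estimate is Proposition \ref{key}, which is uniform in $N$. To prove it, we take Legendre transforms along the torus orbits and apply Moser's inequality on $\IP^1$ to their averages. This replaces the convex geometry used by Wang-Zhu \cite{WZ04} for compact toric manifolds.

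In Section 5, we let $N\to\infty$. The geometry of the limit at infinity is not known in advance, so we use no asymptotic model. Instead we compare the solution on $M_N$ with a fixed metric on $M_R$, $R<N$, which grows more slowly and serves as a barrier. Completeness follows by letting $R\to\infty$.

In Section 6, we check the criterion for the two non-toric manifolds $X_6$ and $X_{11}$, and prove the main results.

\section{Preliminaries}

\subsection{Shrinkers and Fano fibrations}

\begin{definition}
A \emph{Fano fibration} is a projective surjection $\pi:X\to Y$ with connected fibers from a smooth variety to a normal affine variety such that $-K_X$ is $\pi$-ample. We require a $\C^*$-action making $\pi$ equivariant, for which $\cO(Y)$ is non-negatively graded with only constants in degree zero. We write $o\in Y$ for the fixed point and $X_c:=\pi^{-1}(o)$ for the \emph{central fiber}.
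\end{definition}

The fibers of $\pi$ are the maximal compact connected analytic subsets of $X$, so they depend only on the complex manifold.

\begin{theorem}\label{structure}
Let $(X,g,f)$ be a shrinker.
\begin{enumerate}
\item \cite{SZ} $X$ is the total space of a Fano fibration $\pi:X\to Y$.
\item \cite[Proposition 7.2]{LZ} The order of volume growth of $g$ is $2\dim_\C Y$.
\item \cite[Theorems 1.4 and 1.5]{LZ} If $X$ is non-compact, then $g$ is asymptotically conical if and only if $\pi$ is biholomorphic outside a compact set. In that case $g$ is the only shrinker on $X$ up to biholomorphism.
\end{enumerate}
\end{theorem}

\subsection{Contractions of threefolds}
We say that a compact surface $D$ in a smooth threefold is of \emph{point type} if $(D,\cO_D(D))$ is $(\IP^2,\cO(-1))$, $(\IP^2,\cO(-2))$, or $(Q,\cO(-1))$, where $Q\subset\IP^3$ is a quadric of rank three or four. We use the following results in their relative form. See \cite{Mori,Wis,AWview}.

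\begin{theorem}\label{mori}
Let $\varphi:X\to X'$ be a projective surjection with connected fibers from a smooth threefold to a normal variety, with $-K_X$ relatively ample.
\begin{enumerate}
\item If all fibers have dimension at most one, then $X'$ is smooth and $\varphi$ is an isomorphism, the blowup of a smooth (possibly disconnected) curve, or a conic bundle.
\item If $\varphi$ is the birational contraction of an extremal ray, then its exceptional locus is a prime divisor $D$. Either $\varphi$ is the blowup of a smooth curve in a smooth threefold, or $D$ is of point type and is contracted to a point.
\item If $\varphi$ contracts a surface $D$ of point type to a point $o$ and is an isomorphism elsewhere, then $\varphi$ is the blowup of $o$. In the three cases above, $(X',o)$ is respectively smooth, the germ of $\C^3/\{\pm1\}$, or a hypersurface singularity whose tangent cone is the cone over $Q$.
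\end{enumerate}
\end{theorem}

\subsection{An existence criterion}\label{setup}
Let $X$ be a smooth non-compact variety of dimension $n$ with an effective action of $\T_\C=(\C^*)^r$, where $r\in\{n,n-1\}$, and let $\T=(S^1)^r$. Suppose that $X$ has an equivariant closed embedding in the product of a projective space and an affine space. Suppose further that this embedding is given by non-zero sections $s_j\in H^0(X,-kK_X)$ of weights $k\alpha_j$ and non-zero functions $g_i$ of weights $\beta_i$. We call $\zeta\in\R^r$ a \emph{Reeb vector} if $\la\beta_i,\zeta\ra>0$ for all $i$, and we assume that Reeb vectors exist.

A \emph{monomial} is a formal product $\prod s_j^{c_j/k}\prod g_i^{d_i}$ with real exponents $c_j,d_i\ge0$ and $\sum c_j=1$. Its weight is $\sum c_j\alpha_j+\sum d_i\beta_i$. The weights of all monomials form a polyhedron $P\subset\R^r$.

If $r=n-1$, we assume that $X$ contains an invariant Zariski open set
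\[
X^\circ=(\IP^1\setminus\Sigma)\times\T_\C,\qquad \Sigma\text{ finite},
\]
on which no $s_j$ or $g_i$ vanishes. We denote its coordinates by $(z,\tau)$. On $X^\circ$, each $g_i$ is a character times a rational function of $z$. Each $s_j$ is a character times $(\bigwedge\tau_l\partial_{\tau_l})^{k}$ times a rational section of $-kK_{\IP^1}$. A monomial therefore has an order $o_p\in\R$ at each $p\in\IP^1$. These orders vanish off $\Sigma$ and satisfy $\sum_po_p=2$. For $\alpha\in P$, set
\[
b_p(\alpha):=\min\{o_p\text{ of monomials of weight }\alpha\},\qquad m(\alpha):=2-\sum_pb_p(\alpha).
\]
If $r=n$, we let $X^\circ=\T_\C$ and $m\equiv1$. In that case all terms involving $\IP^1$ are to be deleted from the formulas that follow.

Lemma \ref{legendre} will show that $m>0$ on the interior of $P$ and that $0$ lies in this interior. Also, $m(\alpha+\beta_i)\ge m(\alpha)$. Hence
\[
\mathbb W(\zeta):=\int_Pe^{-\la\alpha,\zeta\ra}m(\alpha)\,d\alpha
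\]
is finite, strictly convex, and proper on the open cone of Reeb vectors. Let $\xi$ be its minimizer, and let $\nu$ be the probability measure proportional to $e^{-\la\alpha,\xi\ra}m(\alpha)\,d\alpha$. Its barycenter is $0$.

\begin{theorem}\label{existence}
Suppose that $r=n$, or that $r=n-1$ and
\begin{equation}\label{criterion}
\int_P\Big(b_p+\frac m2\Big)d\nu<1\qquad\text{for all }p\in\IP^1.
\end{equation}
Then $X$ carries a complete $\T$-invariant shrinker.
\end{theorem}

Condition \eqref{criterion} is a non-compact analog of the stability condition for Fano varieties of complexity one studied in \cite{IS}.

We write a smooth $\T$-invariant volume form on $X$ as $e^{-\phi}$, and its Ricci form as $\omega_\phi$. For $\zeta\in\R^r$, let $V_\zeta$ generate the flow $s\mapsto e^{s\zeta/2}\in\T_\C$. Define $\mu_\phi:X\to\R^r$ by
\[
\mathcal L_{V_\zeta}e^{-\phi}=-\la\mu_\phi,\zeta\ra e^{-\phi}.
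\]
If $\omega_\phi>0$, then $\mathcal L_{V_\zeta}\omega_\phi=\ddb\la\mu_\phi,\zeta\ra$ and $2V_\zeta=\nabla\la\mu_\phi,\zeta\ra$. A solution of
\begin{equation}\label{soliton}
e^{-\la\mu_\phi,\xi\ra}\omega_\phi^n=\mathrm{const}\cdot e^{-\phi}
\end{equation}
therefore satisfies the shrinker equation with $f=\la\mu_\phi,\xi\ra$.

\subsection{Monge-Amp\`ere equations on orbifolds}

\begin{theorem}\label{tools}
Let $(M,\omega)$ be a compact K\"ahler orbifold of dimension $d$. Write $\omega^\varphi:=\omega+\ddb\varphi$, which is required to be positive, and let $H>0$ be smooth.
\begin{enumerate}
\item \cite{Kol,EGZ} If $(\omega^\varphi)^d=H\omega^d$, then $\operatorname{osc}\varphi$ is bounded in terms of $(M,\omega)$, $q>1$, and $\|H\|_{L^q}$.
\item \cite{Yau} For $\eps>0$, the equation $(\omega^\varphi)^d=e^{\eps\varphi}H\omega^d$ has a unique smooth solution.
\item \cite{Zhu,TZ,ShZ} Let $\omega$ be the Ricci form of a probability volume form $\Omega$ that is invariant under a compact group $K$ of automorphisms. Let $\lambda$ be a central element of $\operatorname{Lie}K$, with Hamiltonian $f_\varphi$ for $\omega^\varphi$ normalized by $\int e^{-f_\varphi}(\omega^\varphi)^d=1$. The equations
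\[
e^{-f_\varphi}(\omega^\varphi)^d=e^{-s\varphi}\Omega
\]
have a smooth family of $K$-invariant solutions $\varphi_s$ on a maximal interval $[0,s_*)$ with $0<s_*\le1$. If $\varphi_s$ is uniformly bounded, then $s_*=1$ and a subsequence converges smoothly to a solution for $s=1$.
\end{enumerate}
\end{theorem}

\section{Classification of Fano fibrations}

This section proves the necessity part of Theorem \ref{main}.

\begin{prop}\label{list}
If $\pi:X\to Y$ is a Fano fibration with $\dim X=3$ and $\dim Y\ge2$, then $X$ is isomorphic to one of $X_1,\dots,X_{13}$.
\end{prop}

We start with three observations. Every non-empty closed invariant subset of $X$ meets $X_c$. Every compact surface lies in $X_c$, for otherwise its translates would be dense and $Y$ would be a curve. Finally, the weights on $Y$ are positive, so homogeneous power series are polynomials. In particular, $Y$ is an affine space with a linear action if it is smooth at $o$, and squares can be completed by homogeneous polynomial substitutions.

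The next two lemmas are the base cases of an induction.

\begin{lemma}\label{nosurface}
If $X$ contains no compact surface, then $X$ is $X_1$, $X_7$, $X_9$, $X_{10}$, or $X_{11}$.
\end{lemma}

\begin{proof}
By Theorem \ref{mori}(i), $Y$ is an affine space. If $\pi$ is birational, it is an isomorphism or the blowup of a smooth invariant curve. Such a curve is an axis in suitable homogeneous coordinates, so we get $X_1$ or $X_7$.

Otherwise $\pi$ is a conic bundle over $\C^2$. The graded projective module $H^0(X,-K_X)$ is free of rank three, so $X\subset\IP^2\times\C^2$ is cut out by a weighted homogeneous quadratic form. We split off the part that is non-degenerate at $o$. If the rank at $o$ is three, then $X=X_9$. If it is two, the equation is $x_0x_1+ax_2^2=0$. Smoothness of $X$ forces $da(o)\ne0$, so $a$ is a homogeneous coordinate and $X=X_{10}$.

If the rank is one, the equation is $x_0^2+q(x_1,x_2)=0$, where the binary quadratic form $q$ vanishes at $o$. Since $X$ is smooth, the two first derivatives of $q$ at $o$ span a base point free pencil. This pencil contains exactly two squares, and each is preserved by $\C^*$. Taking them to be $x_1^2$ and $x_2^2$, we find that
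\[
q=a_1x_1^2+2bx_1x_2+a_2x_2^2,
\]
where $a_1,a_2$ are homogeneous coordinates and $b$ vanishes to second order at $o$. The weight of $b$ is the mean of the weights of $a_1$ and $a_2$. Assume that $a_2$ has the larger weight. Then $b$ cannot involve $a_2$, so $b=\lambda a_1^l$ with $l\ge2$. Thus
\[
q=a_1(x_1+\lambda a_1^{l-1}x_2)^2+(a_2-\lambda^2a_1^{2l-1})x_2^2,
\]
and $X=X_{11}$.
\end{proof}

By the relative cone theorem \cite[Theorem 3.25]{KM}, $\overline{NE}(X/Y)$ is spanned by finitely many extremal rays. Each is generated by a curve and can be contracted over $Y$. These contractions are equivariant because $\C^*$ is connected.

\begin{lemma}\label{pointtype}
If $X$ contains a compact surface and all compact surfaces are of point type, then $X$ is $X_2$, $X_3$, $X_4$, or $X_6$.
\end{lemma}

\begin{proof}
Distinct surfaces $D,D'$ of point type are disjoint. Indeed, a curve $\Gamma\subset D\cap D'$ would satisfy $D\cdot\Gamma<0$, whereas the effective divisor $D|_{D'}$ is nef on $D'$.

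Fix a compact surface $D$ and suppose that $X_c\ne D$. Since $X_c$ is connected, some compact curve meets $D$ positively. Hence so does some extremal ray, and its contraction $\varphi$ is finite on $D$. If $\varphi$ were of fiber type, its target would be the compact surface $\varphi(D)$, which cannot surject onto $Y$. So $\varphi$ has an exceptional divisor $D'\neq D$ that meets $D$. By the first paragraph $D'$ is non-compact, so $\varphi(D')$ is an irreducible non-compact curve. But it contains the compact curve $\varphi(D\cap D')$, which is impossible.

Thus $X_c=D$. Then $-D$ is $\pi$-ample near $X_c$, and by the action it is $\pi$-ample everywhere. It follows that $\pi$ is an isomorphism off $D$, and Theorem \ref{mori}(iii) applies. If $Y$ is smooth, we get $X_2$. In the second case the canonical double cover of $Y$ is a smooth affine cone, so $Y=\C^3/\{\pm1\}$ and $X=X_3$. In the third case, completing squares gives $Y=\{x_1x_2+x_3^2+x_4^l=0\}$ or $Y=\{x_1x_2+x_3^2=0\}\subset\C^4$. The blowup of $o$ is smooth only for $l=2,3$, which give $X_4$ and $X_6$.
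\end{proof}

\begin{proof}[Proof of Proposition \ref{list}]
We induct on the number of compact surfaces. By the two lemmas, we may assume that some compact surface $D$ is not of point type.

A general very ample divisor $H$ is generically finite over its image in $Y$, and the curve $D\cap H$ is contracted. Hence $D^2\cdot H<0$, and $D$ is negative on some extremal ray. By Theorem \ref{mori}(ii), $X$ is the blowup of a smooth threefold $X'$ over $Y$ along a smooth compact curve $C\subset X'_c$, with exceptional divisor $D$.

Write $\deg\Gamma:=-K_{X'}\cdot\Gamma$ for compact curves $\Gamma\subset X'$. Since $-K_X$ is the pullback of $-K_{X'}$ minus $D$, its ampleness has two consequences.
\begin{enumerate}[label=(\alph*)]
\item If $\Gamma\ne C$ has proper transform $\widetilde\Gamma$, then $\deg\Gamma>D\cdot\widetilde\Gamma\ge0$. In particular, $C$ meets no other curve of degree one.
\item If $C\cong\IP^1$ has normal bundle $\cO(a)\oplus\cO(b)$, then $a,b\ge-1$. Indeed, $-K_X$ has degree $b+2$ on the section of $D$ defined by the subbundle $\cO(a)$.
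\end{enumerate}

\begin{claim}
$X'\to Y$ is a Fano fibration.
\end{claim}

\begin{proof}
The cone $\overline{NE}(X'/Y)$ is spanned by finitely many curves. By (a) and Kleiman's criterion, it suffices to show that $\deg C>0$. We have
\[
0<K_X^2\cdot D=\deg C+2-2g(C).
\]
If $\deg C\le0$, then $C$ is rational, and (b) gives $a=b=-1$. This would make $D$ of point type.
\end{proof}

By induction $X'$ is on the list, and we go through the cases.
\begin{itemize}[leftmargin=*]
\item $X_1$ has no compact curves.
\item In $X_2$, the lines in $\IP^2$ have degree two. By (a), $C$ is a line, and $X=X_5$.
\item In $X_7$ and $X_9$, the central fiber is a single curve. Blowing it up gives $X_8$ and $X_{12}$, respectively.
\item In $X_{12}$, the central fiber is covered by the curves $\{\mathrm{pt}\}\times e$, which have degree one. By (a), $C$ is one of them, and $X=X_{13}$.
\item In $X_{11}$, the reduced central fiber is a line. Its normal bundle is the kernel of $(0,x_1^2,x_2^2):\cO(1)\oplus\cO\oplus\cO\to\cO(2)$, namely $\cO(1)\oplus\cO(-2)$. This violates (b).
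\end{itemize}
In each remaining case, every curve in the central fiber meets a different curve of degree one, which violates (a). The curves of degree one that we use are the following.
\begin{center}
\begin{tabular}{lll}
$X'$ & central fiber & curves of degree one\\ \hline
$X_3$ & $\IP^2$ & lines\\
$X_4$, $X_6$ & smooth quadric, quadric cone & lines\\
$X_5$ & $\IP^2\cup\mathbb F_2$ & lines in $\IP^2$, fibers of $\mathbb F_2$\\
$X_8$ & $\mathbb F_1$ & fibers, negative section\\
$X_{10}$ & two lines meeting in a point & both lines\\
$X_{13}$ & $(\IP^1\times\IP^1)\cup\mathbb F_1$ & both rulings, fibers of $\mathbb F_1$
\end{tabular}
\end{center}
In the reducible cases $X_5$ and $X_{13}$, the two components meet along a section of the Hirzebruch surface. This completes the induction.
\end{proof}

\section{Solitons on compact approximations}\label{compact}

Throughout this section and the next, $X$ satisfies the hypotheses of Theorem \ref{existence}. We construct a sequence of compact solitons together with an integral estimate that is uniform along the sequence. Unless stated otherwise, constants $c,C>0$ do not depend on $N$.

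\subsection{The orbifolds $M_N$}
Fix a primitive integral Reeb vector $\eta$. Let $\Phi_s$ be the flow of $V_\eta$, and set $h_\phi:=\la\mu_\phi,\eta\ra$. The set $X_c:=\{g_i=0\text{ for all }i\}$ is compact, and every backward orbit of $\Phi_s$ converges to a fixed point in $X_c$. Our reference volume form $e^{-\psi}$ is given by
\[
\psi:=\frac1k\log\sum_j|s_j|^2+\sum_i|g_i|^2.
\]
Then $\omega_\psi>0$, and $h_\psi$ is proper and bounded below. Fix an integer $N_0\ge2$ such that $h_\psi<N_0-1$ on $X_c$.

For $N\ge N_0$, let $\C^*$ act on $X\times\C^N$ by $\eta$ and by scalar multiplication. The product of $e^{-\psi}$ with the Gaussian volume form has moment map $h_\psi+|u|^2-N$, where $u\in\C^N$. The zero set of this map is compact, contains no fixed point, and meets exactly those orbits that lie outside $X_c\times\{0\}$. K\"ahler reduction therefore gives a compact orbifold
\[
M_N:=\big((X\times\C^N)\setminus(X_c\times\{0\})\big)/\C^*
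\]
with a $\T\times U(N)$-invariant volume form whose Ricci form is positive.

The open set $\{u\ne0\}$ is a bundle over $\IP^{N-1}$ with fiber $X$. We identify $X$ with the fiber $u=(\sqrt N,0,\dots,0)$. Its closure is a suborbifold $\overline X=X\cup D_\infty$, which does not depend on $N$ as a complex orbifold. Along $X$, an invariant volume form on $M_N$ can be written as $e^{-\phi}\wedge\omega_{FS}^{N-1}$, where $\omega_{FS}=\ddb\log|u|^2$. In the chart $u=\sqrt N(1,u')$, its local potential is $\Phi_{-\ell}^*\phi+N\ell$ with $\ell=\log(1+|u'|^2)$. Its Ricci form along $X$ is thus
\begin{equation}\label{split}
\omega_\phi+(N-h_\phi)\,\omega_{FS}.
\end{equation}
We call $\phi$ \emph{$N$-admissible} if it arises in this way from a smooth $\T\times U(N)$-invariant volume form on $M_N$ with positive Ricci form. In that case $\omega_\phi$ extends to a K\"ahler form on $\overline X$, and $h_\phi=N$ on $D_\infty$. Up to a constant, the reduced volume form corresponds to the $N$-admissible potential
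\begin{equation}\label{psiN}
\psi_N:=\inf_{s\in\R}\big(\Phi_s^*\psi+N(e^s-s-1)\big)\le\psi.
\end{equation}
Any two $N$-admissible potentials differ by a bounded function. Set $P_N:=P\cap\{\la\alpha,\eta\ra\le N\}$.

\subsection{Legendre transforms and the energy}
Let $\sigma$ be the Fubini-Study form on $\IP^1$ of area $2\pi$. Let $G_p\le0$ satisfy $\ddb G_p=2\pi\delta_p-\sigma$, and set $G:=\sum_{p\in\Sigma}|G_p|$. On $X^\circ$, write $\tau_l=e^{t_l/2+\sqrt{-1}\theta_l}$. We regard $\phi$ as a function of $(z,t)$ by writing its volume form as $e^{-\phi(z,t)}\sigma\,dt\,d\theta$. Then
\[
\omega_\phi=2\sigma+\ddb\phi,\qquad\mu_\phi=\nabla_t\phi.
\]
Define $\phi^\alpha(z):=\inf_t\big(\phi(z,t)-\la\alpha,t\ra\big)$.

\begin{lemma}\label{legendre}
\begin{enumerate}
\item For $\alpha\in P$, we have $\psi^\alpha=\sum_pb_p(\alpha)G_p+O(1+|\alpha|^2)$. The same holds for $\psi_N^\alpha$ on $P_N$, uniformly in $N$, and $\psi_N^\alpha=-\infty$ off $P_N$.
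\item If $\phi$ is $N$-admissible and $\alpha\in\operatorname{int}P_N$, then
\[
u_\alpha:=\phi^\alpha-\sum_pb_p(\alpha)G_p
\]
is bounded, and $\omega_\alpha:=m(\alpha)\sigma+\ddb u_\alpha$ is smooth and positive off $\Sigma$. In particular $m(\alpha)>0$. In the coordinates $(z,\alpha=\mu_\phi,\theta)$ we have $\omega_\phi^n=n!\,\omega_\alpha\,d\alpha\,d\theta$.
\item If $\phi$ is $N$-admissible, then $\int_X\mu_\phi e^{-\phi}=0$. In particular $0\in\operatorname{int}P_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use the identities
\[
\log\sum_j e^{a_j}=\max_{c_j\ge0,\ \sum c_j=1}\sum_j c_j(a_j-\log c_j),\qquad e^a=\sup_{d\ge0}\,(da-d\log d+d).
\]
They express $\psi(z,t)$ as the supremum, over all monomials, of $\la\alpha,t\ra+\sum o_pG_p(z)$ plus a concave function of the exponents. Here $\alpha$ is the weight of the monomial. Since $\eta$ is a Reeb vector, the exponents are $O(1+|\alpha|)$, so the concave function is $O(1+|\alpha|^2)$. By convex duality, $\psi^\alpha$ is the supremum of the last two terms over the monomials of weight $\alpha$. Near $p$, the only unbounded Green's function is $G_p\le0$, and the formula for $\psi^\alpha$ follows.

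With $a=\la\alpha,\eta\ra$, equation \eqref{psiN} gives $\psi_N^\alpha=\psi^\alpha+\inf_s(as+N(e^s-s-1))$. The infimum is $-\infty$ if $a>N$. Otherwise it equals $-(N-a)\log(1-a/N)-a$, which lies in $[-a^2/N,0]$.

(ii) Boundedness follows from (i), because $\phi-\psi_N$ is bounded. The function $\phi(z,\cdot)$ is strictly convex, so by (i) its gradient is a diffeomorphism onto $\operatorname{int}P_N$. The form $2\sigma+\ddb\phi^\alpha=\omega_\alpha$ is the Schur complement of $\nabla_t^2\phi$ in $\omega_\phi$. This gives positivity and the formula for $\omega_\phi^n$. As $u_\alpha$ is bounded, $\omega_\alpha$ has no mass on $\Sigma$ and has total mass $2\pi m(\alpha)$.

(iii) This is the divergence theorem on $M_N$, together with the fact that $\mu_\phi(X^\circ)=\operatorname{int}P_N$.
\end{proof}

For $\lambda_N\in\R^r$ to be chosen, define
\[
v_N(\alpha):=c_N\big(1-\la\alpha,\eta\ra/N\big)^{N-1}e^{-\la\alpha,\lambda_N\ra}\qquad\text{on }P_N.
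\]
By Lemma \ref{legendre}(ii), the pushforward $\nu_N$ of $v_N(\mu_\phi)\omega_\phi^n$ under $\mu_\phi$ is a multiple of $v_Nm\,d\alpha$ and does not depend on $\phi$. We choose $c_N$ and $\lambda_N$ so that $\nu_N$ is a probability measure with barycenter $0$. Thus $\xi_N:=\eta+\lambda_N$ minimizes the convex function
\[
\zeta\longmapsto\int_{P_N}\big(1-\la\alpha,\eta\ra/N\big)^{N-1}e^{\la\alpha,\eta-\zeta\ra}m(\alpha)\,d\alpha .
\]
By dominated convergence, these functions tend to $\mathbb W$ on the Reeb cone. Hence $\xi_N\to\xi$, and $v_N$ converges locally smoothly to a multiple of $e^{-\la\alpha,\xi\ra}$. Moreover $v_N\le Ce^{-c|\alpha|}$ for large $N$, so integrals of functions of polynomial growth against $\nu_N$ converge to their integrals against $\nu$.

For $N$-admissible $\phi$, write $\bar u_\alpha$ for the $\sigma$-mean of $u_\alpha$, and set
\[
\mathcal E_\phi(\alpha):=\bar u_\alpha-\frac1{8\pi m(\alpha)}\int_{\IP^1}|\nabla u_\alpha|^2,\qquad E(\phi):=\int\mathcal E_\phi\,d\nu_N.
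\]
The first quantity is the usual Monge-Amp\`ere energy of the bounded $m(\alpha)\sigma$-subharmonic function $u_\alpha$. It is increasing and concave in $u_\alpha$, and it lies between $\inf u_\alpha$ and $\sup u_\alpha$. Since $\phi^\alpha$ is concave in $\phi$, the functional $E$ is concave. Lemma \ref{legendre}(i) gives
\begin{equation}\label{Eref}
E(\psi_N)\ge-C.
\end{equation}
Along a smooth path, $\dot u_\alpha$ is the value of $\dot\phi$ at the point where $\mu_\phi=\alpha$, and the derivative of $\mathcal E_\phi(\alpha)$ is $(2\pi m)^{-1}\int\dot u_\alpha\,\omega_\alpha$. By Lemma \ref{legendre}(ii),
\begin{equation}\label{dE}
\frac{d}{ds}E(\phi)=\int_X\dot\phi\,v_N(\mu_\phi)\,\omega_\phi^n.
\end{equation}
Finally, replacing $\phi(z,t)$ by $\phi(z,t+t_0)$ adds $\la\alpha,t_0\ra$ to $\mathcal E_\phi(\alpha)$ and leaves $E$ unchanged.

The following estimate is the only place where \eqref{criterion} is used.

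\begin{prop}\label{key}
There exist $q>1$ and $\delta,C>0$ with the following property. For all large $N$ and every $N$-admissible $w$, there is $t_0\in\R^r$ such that
\[
\int e^{-qw(z,t+t_0)+\delta|t|}\,\sigma\,dt\le Ce^{-qE(w)}.
\]
\end{prop}

\begin{proof}
Let $\gamma_l$, $1\le l\le r$, be the signed measure $c\,\alpha_l\,d\alpha$ on a small ball about $0$ in $P$. Normalize it so that $\int\alpha\,d\gamma_l$ is the $l$th basis vector. For small $\eps>0$ and large $N$, the measures $\nu_N\pm\eps\gamma_l$ are probability measures. After translating $w$, we may assume that $\int\mathcal E_w\,d\gamma_l=0$ for all $l$.

Let $\nu'$ be one of these $2r$ measures. Then $\int\mathcal E_w\,d\nu'=E(w)$. Set
\[
W:=\int w^\alpha\,d\nu'=U+\sum_pb_p'G_p,
\]
where $U$ and $b_p'$ are the $\nu'$-averages of $u_\alpha$ and $b_p$. Let $m'$ be the $\nu'$-average of $m$. Averaging the inequality $w\ge w^\alpha+\la\alpha,t\ra$ gives
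\begin{equation}\label{average}
w(z,t)\ge W(z)\pm\eps t_l.
\end{equation}

\begin{claim}\label{MT}
For suitable $q>1$ and $\eps>0$ and all large $N$, we have $\int e^{-qW}\sigma\le Ce^{-qE(w)}$.
\end{claim}

\begin{proof}
If $r=n$, then $W=E(w)$. Suppose that $r=n-1$. By \eqref{criterion}, which includes points where $b_p=0$, there is $\vartheta\in(0,1)$ with
\[
\max_p\int b_p\,d\nu<\vartheta<1-\frac12\int m\,d\nu.
\]
For $q$ close to $1$, $\eps$ small, and $N$ large, we then have $qb_p'\le\vartheta-c$ and $qm'\le2(1-\vartheta)$. In particular, $\int\exp(-\frac q\vartheta\sum b_p'G_p)\,\sigma\le C$. Moser's inequality \cite{Mos} states that
\[
\log\int e^{u}\sigma\le\bar u+\frac1{16\pi}\int|\nabla u|^2+C.
\]
We combine it with H\"older's inequality for the exponents $1/\vartheta$ and $1/(1-\vartheta)$ to get
\begin{align*}
\log\int e^{-qW}\sigma&\le-q\bar U+\frac{q^2}{16\pi(1-\vartheta)}\int|\nabla U|^2+C\\
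&\le-q\Big(\bar U-\frac1{8\pi m'}\int|\nabla U|^2\Big)+C.
\end{align*}
By the Cauchy-Schwarz inequality,
\[
\int|\nabla U|^2\le m'\int\frac1{m(\alpha)}\Big(\int|\nabla u_\alpha|^2\Big)d\nu'(\alpha).
\]
The expression in parentheses in the previous display is therefore at least $\int\mathcal E_w\,d\nu'=E(w)$.
\end{proof}

By \eqref{average}, $e^{-qw}$ is at most $e^{-q\eps\max_l|t_l|}$ times the sum of the $2r$ functions $e^{-qW}$. The proposition follows from Claim \ref{MT}.
\end{proof}

We record two consequences. Suppose that $w$ satisfies
\begin{equation}\label{Lq}
\int e^{-qw+\delta|t|}\,\sigma\,dt\le C.
\end{equation}
Lemma \ref{legendre} shows that for each $R\ge N_0$ there are $c_R,C_R>0$ with
\begin{equation}\label{growth}
c_R|t|-C_R(1+G)\le\psi_R(z,t)\le C_R(1+|t|+G).
\end{equation}
Small multiples of $G$ are exponentially integrable. H\"older's inequality therefore gives, for all $q'>1$ sufficiently close to $1$ in terms of $R$,
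\begin{equation}\label{density}
\int(|t|+G)\,e^{-w}\le C,\qquad\int_Xe^{-q'(w-\psi_R)}e^{-\psi_R}\le C_R.
\end{equation}

\subsection{The continuity method}

\begin{prop}\label{compactsoliton}
For all large $N$, there is an $N$-admissible $\phi_N$ that solves
\begin{equation}\label{eqN}
v_N(\mu_{\phi_N})\,\omega_{\phi_N}^n=e^{-\phi_N}
\end{equation}
and satisfies \eqref{Lq} with a constant independent of $N$.
\end{prop}

\begin{proof}
Set $\psi':=\psi_N+\log\int e^{-\psi_N}$. Since $\psi_N\le\psi$, the added constant is bounded below, so \eqref{Eref} gives $E(\psi')\ge-C$. By \eqref{split}, the path in Theorem \ref{tools}(iii) on $M_N$, for the vector $\lambda_N$, becomes
\[
v_N(\mu_{\phi_s})\,\omega_{\phi_s}^n=e^{-w_s},\qquad \phi_s=\psi'+\varphi_s,\qquad w_s=\psi'+s\varphi_s.
\]
Differentiating $\int e^{-w_s}=1$ gives $\int(\varphi_s+s\dot\varphi_s)e^{-w_s}=0$. By \eqref{dE} and concavity,
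\[
\frac d{ds}\Big(s\big(E(\phi_s)-E(\psi')\big)\Big)=E(\phi_s)-E(\psi')-\int\varphi_se^{-w_s}\ge0.
\]
Thus $E(\phi_s)\ge E(\psi')$. Using concavity again, we get $E(w_s)\ge-C$. By Proposition \ref{key}, the translate of $w_s$ by some $t_0=t_0(s)$ satisfies \eqref{Lq}.

We next bound $t_0$ for $0<s<1$, by an argument from \cite{WZ04}. In this paragraph, constants may depend on $N$. Lemma \ref{legendre}(iii) gives $\int\mu_{w_s}e^{-w_s}=0$. Since $\nu_N$ has barycenter $0$, also $\int\mu_{\phi_s}e^{-w_s}=0$. Hence $\int\mu_{\psi_N}e^{-w_s}=0$. By convexity and \eqref{growth},
\[
\la\mu_{\psi_N}(z,t),t\ra\ge\psi_N(z,t)-\psi_N(z,0)\ge c|t|-C(1+G).
\]
As $\mu_{\psi_N}$ is bounded, it follows that
\[
\la\mu_{\psi_N},t_0\ra\ge c|t_0|-C(1+|t-t_0|+G).
\]
We integrate this against $e^{-w_s}$ and apply the first bound in \eqref{density} to the translate of $w_s$. This gives $|t_0|\le C$. Consequently $w_s$ itself satisfies \eqref{Lq}. The second bound in \eqref{density}, with $R=N$, and Theorem \ref{tools}(i) now bound $\operatorname{osc}\varphi_s$. Moreover $\varphi_s$ vanishes somewhere, because $\int e^{-s\varphi_s}e^{-\psi'}=\int e^{-\psi'}$. So $\varphi_s$ is uniformly bounded.

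Theorem \ref{tools}(iii) yields a solution of \eqref{eqN}, and its energy is at least $E(\psi')\ge-C$ with $C$ independent of $N$. Equation \eqref{eqN} is invariant under translation, so Proposition \ref{key} provides the required translate.
\end{proof}

\section{Convergence to a complete shrinker}

We now derive local estimates for $\phi_N$ and pass to the limit. In the four lemmas below we write $\phi=\phi_N$, $\omega=\omega_\phi$, $\mu=\mu_\phi$, and $h=h_\phi$.

Define a $\T$-invariant function $\rho$ on $X\setminus X_c$ by requiring that $\rho=0$ on $\{\sum|g_i|^2=1\}$ and $\rho\circ\Phi_s=\rho+s$. Set $\rho=-\infty$ on $X_c$. The sublevel sets of $\rho$ are compact, and $\rho\to\infty$ at $D_\infty$. If $N>R$, then $V_\eta(\phi-\psi_R)\to N-R$ at $D_\infty$. Therefore
\begin{equation}\label{barrier}
\phi-\psi_R\to+\infty\quad\text{at }D_\infty.
\end{equation}
This will keep the extrema in our maximum principle arguments inside $X$.

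\begin{lemma}\label{lower}
For each $R\ge N_0$, there is $C_R$ such that $\phi_N\ge\psi_R-C_R$ on $X$ for all sufficiently large $N$.
\end{lemma}

\begin{proof}
Let $\hat\omega:=\omega_{\psi_R}$, a K\"ahler form on $\overline X$. By \eqref{split}, the ratio $e^{-\psi_R}/\hat\omega^n$ is $(R-h_{\psi_R})^{R-1}$ times a smooth positive function on $\overline X$. In particular it is bounded. For $\eps=\eps(R)>0$ small, set
\[
H_0:=e^{-(1+\eps)(\phi-\psi_R)}\frac{e^{-\psi_R}}{\hat\omega^n}.
\]
This function is continuous on $\overline X$ by \eqref{barrier}. By \eqref{density} with $q'=(1+\eps)^2$, it satisfies $\|H_0\|_{L^{1+\eps}(\hat\omega^n)}\le C_R$. Choose a smooth $\T$-invariant $H$ with $H_0+1\le H\le H_0+2$, and solve
\[
(\hat\omega+\ddb\chi)^n=e^{\eps\chi}H\hat\omega^n
\]
on $\overline X$. The solution is $\T$-invariant by uniqueness. The maximum principle gives $\chi\le0$. Theorem \ref{tools}(i) then bounds $\operatorname{osc}\chi$, and integrating the equation bounds $\sup\chi$ from below. Hence $\chi\ge-C_R$.

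By \eqref{barrier}, $\phi-\psi_R-\chi$ attains its minimum at a point of $X$. At that point, $\omega\ge\hat\omega+\ddb\chi$ and $\mu=\mu_{\psi_R+\chi}$. The last vector lies in $P_R$ because $\chi$ is bounded. For large $N$ we have $v_N\ge c_R$ on $P_R$. Therefore, at the minimum point,
\[
c_R^{-1}e^{-\phi}\ge\omega^n\ge e^{\eps\chi}H_0\hat\omega^n=e^{-\eps(\phi-\psi_R-\chi)}e^{-\phi}.
\]
This bounds the minimum from below.
\end{proof}

The next estimate is a version of Perelman's gradient estimate for the Ricci potential \cite{ST}. The point is that it does not involve the dimension of $M_N$. Fix $a>0$ such that $\la\alpha,\eta\ra+a\ge1$ on $P$.

\begin{lemma}\label{gradient}
We have $V_\eta h=\frac12|\nabla h|^2\le a(h+a)$.
\end{lemma}

\begin{proof}
We work on $M_N$ with the metric \eqref{split}. Let $\Delta=\tr\ddb$, $\mathcal D:=\Delta-V_{\lambda_N}$, and $Q:=V_\eta h$. Differentiating the soliton equation along $V_\eta$ gives $\mathcal Dh=-h$. The Lie derivative of the K\"ahler form along $V_\eta$ is $\ddb h$, so differentiating once more gives
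\[
\mathcal DQ=|\ddb h|^2-Q.
\]
Here the norm is the Euclidean norm of the eigenvalues.

Let $\Theta>0$ be the maximum of $Q/(h+a)$. At a maximum point, $\nabla^2h(\nabla h)=\nabla Q=\Theta\nabla h$. Thus $\Theta$ is an eigenvalue of $\ddb h$ there, and
\[
0\ge\mathcal D\big(Q-\Theta(h+a)\big)\ge\Theta^2-Q+\Theta h=\Theta^2-a\Theta.
\]
Hence $\Theta\le a$.
\end{proof}

\begin{lemma}\label{upper}
On each compact subset of $X$, both $\mu$ and $\phi-\psi$ are bounded independently of $N$.
\end{lemma}

\begin{proof}
Lemma \ref{lower} gives $\phi\ge\psi-C$ on compact sets. It also gives $e^{-\phi}\le Ce^{-\psi_{N_0}}$ on $X$, and the right-hand side is integrable. Since $\int e^{-\phi}=1$, there is a fixed compact subset of $X^\circ$ that contains a set of measure at least $c$ on which $\phi\le C$. So $u_\alpha\le C(1+|\alpha|)$ on a subset of $\IP^1$ of measure at least $c$. As $u_\alpha$ is $m(\alpha)\sigma$-subharmonic and $m(\alpha)\le C(1+|\alpha|)$, a bound of the same form holds on all of $\IP^1$. Lemma \ref{legendre}(i) now gives $\phi^\alpha\le\psi^\alpha+C(1+|\alpha|^2)$.

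Let $x=(z,t)\in X^\circ$, and take $\alpha=\mu(x)$. Then $\phi(x)=\phi^\alpha(z)+\la\alpha,t\ra$, so for every $s\in\R$,
\begin{equation}\label{shift}
\phi(x)\le\psi(z,t+s\eta)-s\,h(x)+C\big(1+|\mu(x)|^2\big).
\end{equation}
Choose $L_0$ so that $h_\psi\le N_0-1$ on $\{\rho\le-L_0\}$. Suppose that $h(x)=N_0$ and that $s:=-L_0-\rho(x)$ is positive. Then \eqref{shift} yields
\[
\psi(x)-C\le\phi(x)\le\psi(x)+(N_0-1)s-N_0s+C,
\]
so $s\le C$. Hence there is $L$, independent of $N$, such that $h\ne N_0$ on $X^\circ\cap\{\rho\le-L\}$.

The function $h$ increases along $\Phi_s$. At fixed points of $\Phi_s$ it agrees with $h_\psi$, so it is less than $N_0$ there. It follows that $h\le N_0$ on $\{\rho\le-L\}$. Integrating Lemma \ref{gradient} along the flow gives
\[
h+a\le(N_0+a)e^{a(\rho+L)}\qquad\text{on }\{\rho\ge-L\}.
\]
Since $|\mu|\le C(1+|h|)$, the map $\mu$ is locally bounded. Taking $s=0$ in \eqref{shift} completes the proof.
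\end{proof}

For the second order estimate we use the concavity of $\log v_N$, as is done for compact manifolds in \cite{HL,DJL}. Set $\hat\omega:=\omega_{\psi_{N_0}}$ and $u:=\phi-\psi_{N_0}$.

\begin{lemma}\label{laplacian}
There are $A,C>0$ such that $\tr_{\hat\omega}\omega\le Ce^{Au}$ on $X$ for all large $N$.
\end{lemma}

\begin{proof}
Let $\ell:=\log v_N$ and $\zeta:=\nabla\ell(\mu)$. At any given point, we treat $\zeta$ as a constant vector when forming $V_\zeta$. Equation \eqref{eqN} and the concavity of $\ell$ give
\[
\Ric_\omega=\omega+\ddb\,\ell(\mu)\le\omega+\mathcal L_{V_\zeta}\omega.
\]
The form $\hat\omega$ and the torus action are smooth on the compact orbifold $\overline X$. Hence
\[
\tr_{\hat\omega}\mathcal L_{V_\zeta}\omega\le V_\zeta(\tr_{\hat\omega}\omega)+C|\zeta|\tr_{\hat\omega}\omega.
\]
Set $\mathcal D:=\Delta_\omega+V_\zeta$. The Aubin-Yau inequality
\[
\Delta_\omega\log\tr_{\hat\omega}\omega\ge-\frac{\tr_{\hat\omega}\Ric_\omega}{\tr_{\hat\omega}\omega}-C_0\tr_\omega\hat\omega
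\]
then gives the first of the following two relations, and the second is immediate:
\begin{align*}
\mathcal D\log\tr_{\hat\omega}\omega&\ge-1-C|\zeta|-C_0\tr_\omega\hat\omega,\\
\mathcal Du&=n-\tr_\omega\hat\omega+\la\zeta,\mu-\mu_{\psi_{N_0}}\ra.
\end{align*}

Take $A=C_0+1$. For each $N$, the function $\tr_{\hat\omega}\omega$ is bounded on $\overline X$. By \eqref{barrier}, $\log\tr_{\hat\omega}\omega-Au$ therefore attains its maximum in $X$. At that point,
\begin{equation}\label{maxpoint}
0<\tr_\omega\hat\omega\le C+C|\zeta|+A\la\zeta,\mu\ra.
\end{equation}
We have $-\zeta=(\kappa-1)\eta+\xi_N$, where $\kappa=(N-1)/(N-h)$. If $h\ge1$, then $\kappa\ge1$. Since $\xi_N$ converges to a Reeb vector, it follows in that case that $|\zeta|\le C\kappa$ and $-\la\zeta,\mu\ra\ge c\kappa h-C$. Thus \eqref{maxpoint} forces $h\le C$.

For large $N$, the quantities $\zeta$, $\ell(\mu)$, and $\tr_\omega\hat\omega$ are therefore bounded at the maximum point. There,
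\[
\tr_{\hat\omega}\omega\le C(\tr_\omega\hat\omega)^{n-1}\frac{\omega^n}{\hat\omega^n}\le Ce^{-u}.
\]
As $u\ge-C$ by Lemma \ref{lower}, the maximum is bounded above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
By Lemmas \ref{upper} and \ref{laplacian} and equation \eqref{eqN}, the metrics $\omega_{\phi_N}$ are uniformly equivalent to $\hat\omega$ on compact sets. The local potentials are thus bounded in $C^{1,\gamma}$ for every $\gamma<1$, so $\omega_{\phi_N}^n$ is locally bounded in $C^\gamma$. The $C^{2,\gamma'}$ estimate of \cite{Wang} and Schauder theory give local bounds of all orders. A subsequence therefore converges locally smoothly to a solution $\phi$ of \eqref{soliton} with $\omega_\phi>0$.

It remains to prove completeness. Lemma \ref{lower} gives $\phi\ge\psi_R-C_R$ for every $R\ge N_0$. Let $\rho(x)>0$, and set $x':=\Phi_{-\rho(x)}(x)$, which lies in the compact set $\{\rho=0\}$. Since $h_\phi$ increases along the flow, for $x\in X^\circ$ we have
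\[
\rho(x)h_\phi(x)\ge\phi(x)-\phi(x')\ge\psi_R(x)-\psi_R(x')-C_R=\int_0^{\rho(x)}h_{\psi_R}(\Phi_sx')\,ds-C_R.
\]
By continuity, the inequality between the two outer terms holds for all $x$ with $\rho(x)>0$. Now $h_{\psi_R}\to R$ uniformly as $\rho\to\infty$, so $\liminf_{\rho\to\infty}h_\phi\ge R$. As $R$ is arbitrary, $h_\phi$ is proper. By Lemma \ref{gradient}, $\sqrt{h_\phi+a}$ is a proper function with bounded gradient. Hence $\omega_\phi$ is complete.
\end{proof}

\section{Existence on the thirteen threefolds}

All of the $X_j$ except $X_6$ and $X_{11}$ are toric. We first verify \eqref{criterion} for these two.

Each is defined by an equation $\Psi_1+\Psi_2+\Psi_3=0$, where the $\Psi_i$ are products of coordinates. Let $\T_\C\cong(\C^*)^2$ be the group of diagonal automorphisms that preserve the ratios of the $\Psi_i$. Let $X^\circ$ be the locus where no coordinate vanishes. The map $[\Psi_1:\Psi_2:\Psi_3]$ sends $X^\circ$ onto a line minus the three points $p_i=\{\Psi_i=0\}$, and it makes $X^\circ$ a trivial $\T_\C$-bundle. For the fiber coordinates $\tau$, one can take $(x_1/x_3,x_3/x_4)$ on $X_6$ and $(x_1/x_0,x_2/x_0)$ on $X_{11}$. We write $o_i$ and $b_i$ for $o_{p_i}$ and $b_{p_i}$.

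We identify anticanonical sections with polynomials by means of the Poincar\'e residue. Let $\Psi$ be the product of all the coordinates. Then $\Psi/\Psi_i$ has weight zero, and it corresponds to a vector field on $\IP^1$ vanishing at the two points $p_j$ with $j\neq i$. A monomial of weight zero with orders $o_1,o_2,o_3$ therefore has the same exponents as
\begin{equation}\label{orders}
\Psi\cdot\Psi_1^{o_1-1}\Psi_2^{o_2-1}\Psi_3^{o_3-1}.
\end{equation}
For monomials of arbitrary weight $\alpha$, the resulting formulas for the $o_i$ hold up to linear functions of $\alpha$. Those functions sum to zero and have $\nu$-average zero, so we omit them.

In both examples, once $\alpha$ is fixed, each constraint on the exponents is a lower bound for a single $o_i$. The orders of the monomials of weight $\alpha$ thus fill the triangle
\begin{equation}\label{triangle}
\{o_i\ge b_i(\alpha),\ o_1+o_2+o_3=2\}.
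\end{equation}
On this triangle, $o_i$ ranges over $[b_i,b_i+m]$.

\begin{prop}\label{conic}
$X_{11}$ satisfies \eqref{criterion}.
\end{prop}

\begin{proof}
Here $-K_X=\cO(1)$. We take $x_0,x_1,x_2$ as the sections $s_j$, and $a_1,a_2$ as the functions $g_i$. The exponents $A_0,A_1,A_2$ of $x_0,x_1,x_2$ in a monomial are non-negative with sum $1$. By \eqref{orders}, $o_i=(A_{i-1}+1)/2\in[\frac12,1]$. Hence $b_i+m\le1$ and $0<m\le\frac12$ on the interior of $P$. This gives $b_p+m/2<1$ for every $p$.
\end{proof}

For $X_6$, the criterion depends on the position of the soliton vector field.

\begin{prop}\label{cusp}
$X_6$ satisfies \eqref{criterion}.
\end{prop}

\begin{proof}
Here $-K_X$ is linearly equivalent to minus the exceptional divisor. We use $x_1,\dots,x_4$ both as the $s_j$ and as the $g_i$. The monomials are $x_1^{A_1}\cdots x_4^{A_4}$ with $A_i\ge0$ and $\sum A_i\ge1$. The weight and the orders of such a monomial are
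\[
\alpha=\big(A_1-A_2,\ 3(A_1+A_2+A_3)+2A_4-5\big),\quad o_1=A_1,\quad o_2=\frac{A_3+1}2,\quad o_3=\frac{A_4+2}3.
\]
Replacing $x_3^2$ by $x_1x_2$ preserves the weight and the degree, so $b_2=\frac12$. The monomials of weight $\alpha$ with $A_3=0$ form an edge of \eqref{triangle}. Along this edge, $o_1$ and $o_3$ cover their full ranges, which have length $m(\alpha)$. Consequently $m\,d\alpha$ is a multiple of the image of Lebesgue measure on
\[
\{A_1,A_2,A_4\ge0,\ A_1+A_2+A_4\ge1\}.
\]

Set $l:=A_1+A_2$. By the symmetry $x_1\leftrightarrow x_2$, the minimizer of $\mathbb W$ has the form $(0,\xi)$ with $\xi>0$. Let $\mathbb E$ denote the mean over the above region with respect to the density $e^{-\xi(3l+2A_4)}$. The barycenter condition reads
\[
3\,\mathbb El+2\,\mathbb EA_4=5.
\]
In particular $\mathbb El\le\frac53$. Given $l$, the variable $A_1$ is uniformly distributed on $[0,l]$. Also, $o_1-b_1\le\min(A_1,A_2)$. Therefore
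\begin{gather*}
\int\frac m2\,d\nu=\mathbb E(o_1-b_1)\le\frac{\mathbb El}4\le\frac5{12},\qquad\int\Big(b_1+\frac m2\Big)d\nu=\mathbb EA_1\le\frac56,\\
\int\Big(b_2+\frac m2\Big)d\nu\le\frac{11}{12},\qquad\int\Big(b_3+\frac m2\Big)d\nu=\frac{\mathbb EA_4+2}3=\frac32-\frac{\mathbb El}2 .
\end{gather*}
It remains to prove the following.

\begin{claim}
$\mathbb El>1$.
\end{claim}

\begin{proof}
Integrating out $A_4$, we see that the density of $l$ is proportional to $le^{\xi(1-l)}$ on $[0,1]$ and to $le^{-3\xi(l-1)}$ on $[1,\infty)$. The same integration shows that $\mathbb W(0,y)$ is a constant multiple of $y^{-3}e^{2y}(9e^y-8-6y)$. Hence
\[
\frac d{dy}\log\mathbb W(0,y)=3-\frac3y+\frac{2+6y}{9e^y-8-6y}.
\]
Since $e^{4/5}<\frac94$, the value of this expression at $y=\frac45$ exceeds $-0.75+6.8/7.45>0$. By convexity, $\xi<\frac45$. It follows that
\[
\int_1^\infty l(l-1)e^{-3\xi(l-1)}dl=\frac1{9\xi^2}+\frac2{27\xi^3}>0.31.
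\]
On the other hand, convexity of the exponential gives
\[
\int_0^1l(1-l)e^{\xi(1-l)}dl\le\frac{1+e^\xi}{12}<0.28.
\]
Thus $\mathbb E(l-1)>0$.
\end{proof}

This completes the verification of \eqref{criterion}.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
If $X$ carries a shrinker of superquadratic volume growth, then by Theorem \ref{structure} it is a Fano fibration with $\dim Y\ge2$. Proposition \ref{list} places it on the list.

Conversely, each of the eleven toric manifolds is projective over $\C^2$, $\C^3$, $\C^3/\{\pm1\}$, or the cone over $\IP^1\times\IP^1$. We check that $-K_X$ is positive on the compact invariant curves, so that it is relatively ample. This is immediate for the line bundles and the products. For $X_5$, $X_8$, and $X_{13}$, the blown-up curve has normal bundle $\cO(\pm1)\oplus\cO(-1)$ or $\cO\oplus\cO(-1)$, and every other compact invariant curve meeting it has degree two and meets it once transversally. Positivity then follows from the computations (a) and (b) in Section 3.

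Theorem \ref{existence} now gives a shrinker on each of these eleven manifolds. Together with Propositions \ref{conic} and \ref{cusp}, it also gives one on $X_{11}$ and on $X_6$. The volume growth is given by Theorem \ref{structure}(ii).

Finally, the thirteen manifolds are distinguished by three invariants: the dimension of $Y$, whether $Y$ is smooth, and the isomorphism types of the fibers of $\pi$, including their multiplicities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{AC}]
The map $\pi$ is biholomorphic outside a compact set precisely for $X_1,\dots,X_6$. The result follows from Theorem \ref{main} and Theorem \ref{structure}(iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
Let $\pi:X\to Y$ be the Fano fibration of a singularity model, obtained along times $t_i$. It suffices to show that $\dim Y\ge\dim M'$. Set $k:=3-\dim Y$, which we may assume to be positive.

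A general fiber $S$ of $\pi$ is a Fano manifold of dimension $k$ with trivial normal bundle. By \cite{KMM}, there is a map $\gamma:\IP^1\to S$ with $\gamma^*TS$ ample. Then $H^1(\gamma^*TX(-1))=0$. Hence, near $\gamma$, the holomorphic maps $\IP^1\to X$ form a smooth family on which evaluation at $0$ is a submersion. On the fibers of this submersion, evaluation at $\infty$ has rank $k$.

The complex structures on the rescaled copies of $M$ converge smoothly to that of $X$. By the implicit function theorem, for large $i$ there is a nearby family of rational curves in $M$. Its members pass through every point of an open set, and those through a given point sweep out a set of dimension at least $k$.

These curves have $\omega_{t_i}$-area $O(T-t_i)$ and fixed anticanonical degree. Since
\[
\Pi^*[\omega']=[\omega_{t_i}]-2\pi(T-t_i)c_1(M),
\]
their images under $\Pi$ have area $O(T-t_i)$. The areas of compact curves in $M'$ have a positive lower bound, so for large $i$ all of these curves are contracted by $\Pi$. The general fiber of $\Pi$ therefore has dimension at least $k$, and $\dim M'\le\dim Y$.
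\end{proof}

\end{document}
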